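\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\labelenumi}{(\roman{enumi})}
\allowdisplaybreaks

\title{Existence and non-uniqueness of energy-conserving solutions for a string vibrating against an obstacle of general shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A string which rebounds elastically from a rigid obstacle is described by the wave equation with a unilateral constraint and a local conservation law for the energy. Schatzman proved existence and uniqueness in 1980 for obstacle profiles with $\varphi''\ge0$. For general profiles, the known existence theorems give weak solutions which may lose energy. We prove that energy-conserving solutions exist for all admissible data of finite energy, without any condition on the curvature. External forces, corners, two obstacles and vector-valued displacements are allowed. The proof replaces the impact law by a one-sided inequality and an energy inequality, and shows that both survive the limit in an exponential penalization. We also prove that Schatzman's condition is sharp for uniqueness: if a $C^2$ profile has $\varphi''<0$ at some point, then two energy-conserving solutions start from the same data, with no external force.
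\end{abstract}

\noindent{\it AMS Subject classifications:} 35L86, 35L05, 35A01, 35A02, 74K05, 74M20.\\[2mm]
{\it Keywords:} vibrating string, hyperbolic obstacle problem, elastic impact, energy conservation, penalization, existence, non-uniqueness.

\section{Introduction}

A string striking a fingerboard, a curved bridge or the floor is the simplest model of impact in a continuum. The equation of motion and the non-penetration condition do not determine its evolution, because they say nothing about the speed of the rebound. An impact law has to be added. For a perfectly elastic impact, this law states that energy is conserved locally.

The mathematical study goes back to Amerio and Prouse \cite{AP75}, who treated a flat wall. Schatzman \cite{Sch80a} formulated the problem in the energy space. She proved existence and uniqueness for the constraint $u\ge\varphi$ when $\varphi''\ge0$, which she calls a concave obstacle. A point obstacle is treated in \cite{Sch80b}. Bamberger and Schatzman \cite{BS83} found an explicit formula for a flat obstacle and proved that in this case penalized solutions converge strongly to the energy-conserving solution. For a general obstacle they obtained only a weak limit, which need not conserve energy. Further constructions of weak solutions without an impact law are given in \cite{Mar85,BNO19}. Fern\'andez-Real and Figalli \cite{FF20} review the theory and prove Lipschitz bounds for single and double obstacle problems. For inelastic contact of a damped string we refer to \cite{MT24}.

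The sign of $\varphi''$ matters because the gap $z=u-\varphi$ solves $z_{tt}-z_{xx}=\varphi''$ away from contact. If $\varphi''\ge0$, this term does not drive the string back after a rebound. If $\varphi''<0$, or in the presence of gravity, impacts may accumulate and coexist with regions of resting contact. One can then no longer proceed from one impact line to the next. Compactness arguments meet another difficulty: approximate solutions could transfer energy to ever finer oscillations. To our knowledge, both existence and uniqueness of energy-conserving solutions have remained open for general obstacles.

This work answers both questions. Existence holds for every Lipschitz profile whose derivative has at most countably many discontinuities, and for a large class of vector-valued constraints (Theorem \ref{thm:exist}). For $C^2$ profiles, uniqueness holds for all data if and only if $\varphi''\ge0$ (Theorem \ref{thm:nonunique} and Corollary \ref{cor:iff}). The results concern one space dimension. Membranes without symmetry are not covered.

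The existence proof uses the idea behind the weak formulation of Heinemann and Kraus \cite{HK11} for irreversible damage. Their flow rule contains a product of a force and a rate which cannot be passed to the limit. They replace the flow rule by a one-sided variational inequality and an energy inequality, and use uniform convergence to handle the set where the constraint is active. Here the critical product is that of the contact force and the velocity. The corresponding one-sided inequality says that the string leaves the obstacle \emph{at least} as fast as it arrives. Since the total energy cannot increase, every rebound must then be exactly elastic.

The main step is to obtain the one-sided inequality from uniform convergence of the displacements. We use the penalty force $e^{-z/\eps}$ and study
\[
-\eps\log\int e^{-z/\eps},
\]
with the integral taken over a piece of a characteristic line. This quantity converges to the minimum of the gap on that piece. Up to small errors, its transversal derivative is bounded by a \emph{linear} expression in the first derivatives of $u$, so that oscillations do no harm. For a flat obstacle without forces, the penalized equation is Liouville's equation. Replacing an extremum by such an exponential integral is familiar from the version of Pitman's theorem due to Matsumoto and Yor \cite{MY00}. We do not use integrability or an explicit solution formula for the nonlinear problem.

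Section \ref{sec:model} introduces the model and Section \ref{sec:ass} lists the assumptions. Section \ref{sec:weak} contains the weak formulation and the main theorems. Existence is proved in Section \ref{sec:proof} and non-uniqueness in Section \ref{sec:non}.

\section{Model}\label{sec:model}

The string occupies the interval $[0,L]$ and has fixed ends. Its displacement is $u(t,x)\in\R^N$, where $N\ge1$. Density and tension are normalized to one, so that the energy is
\[
\E(t)=\frac12\int_0^L|u_t(t,x)|^2+|u_x(t,x)|^2\dd x .
\]
The obstacle is described by a function $g(x,y)$, and a displacement $y$ is allowed at $x$ if $g(x,y)\ge0$. With an external force $f$ and a scalar contact pressure $\mu$, the evolution is governed by
\begin{subequations}\label{eq:model}
\begin{align}
&\textit{Momentum balance:}&&u_{tt}-u_{xx}=f(t,x,u)+\nabla_yg(x,u)\,\mu,\label{eq:mom}\\
&\textit{Contact:}&&g(x,u)\ge0,\quad\mu\ge0,\quad g(x,u)\,\mu=0,\label{eq:contact}\\
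&\textit{Elastic impact:}&&\partial_t\tfrac12\big(|u_t|^2+|u_x|^2\big)-\partial_x(u_t\cdot u_x)=f(t,x,u)\cdot u_t.\label{eq:local}
\end{align}
\end{subequations}
The boundary and initial conditions are
\begin{equation}\label{eq:ibc}
u(t,0)=u(t,L)=0,\qquad u(0)=u_0,\qquad u_t(0)=u_1.
\end{equation}
The classical problem has $N=1$ and $g(x,y)=y-\varphi(x)$. Two $C^1$ obstacles $\varphi_1<\varphi_2$ correspond to $g=(y-\varphi_1)(\varphi_2-y)$. With $N=2$ one obtains, for example, a string whirling in a tube of variable, not necessarily convex, cross-section.

\section{Assumptions and Notation}\label{sec:ass}

Let $T>0$ be arbitrary and set $Q=(0,T)\times(0,L)$.
\begin{itemize}
\item[(A1)] \textit{Obstacle.} $g(x,y)=G(x,y)-\varphi(x)$, where $G\in C^1([0,L]\times\R^N)$ and $\varphi$ is Lipschitz. The derivative $\varphi'$ has a bounded representative which is continuous at every point outside a countable set $Z$.
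\item[(A2)] \textit{Non-degeneracy.} $\nabla_yg\ne0$ on $\{g=0\}$, and $g(0,0)>0$, $g(L,0)>0$.
\item[(A3)] \textit{Force.} $f:Q\times\R^N\to\R^N$ is a Carath\'eodory function with $|f(t,x,y)|\le h_0(t,x)+C|y|$ for some $h_0\in L^2(Q)$.
\item[(A4)] \textit{Data.} $u_0\in H^1_0(0,L;\R^N)$, $u_1\in L^2(0,L;\R^N)$, $g(\cdot,u_0)\ge0$, and $\nabla_yg(\cdot,u_0)\cdot u_1\ge0$ a.e.\ on $\{g(\cdot,u_0)=0\}$.
\end{itemize}
Condition (A1) includes all $C^1$ profiles, all polygonal ones and, more generally, all profiles with $\varphi'\in BV$. We write $\E_0$ for the energy of $(u_0,u_1)$.

With a function $u\in C(\overline Q;\R^N)\cap H^1(Q;\R^N)$ vanishing at $x=0,L$ we associate
\begin{equation}\label{eq:notation}
z=g(x,u),\qquad n=\nabla_yg(x,u),\qquad\gamma=\partial_xG(x,u)-\varphi'(x),\qquad F=f(t,x,u).
\end{equation}
All objects are extended $2L$-periodically to $x\in\R$. The functions $u,u_0,u_1,n,\gamma,F$ are extended oddly, while $z$, the pressures and the set $Z$ are extended evenly.

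We use the characteristic coordinates $\xi=(t+x)/2$ and $\eta=(t-x)/2$, and keep the same letter for a function in both coordinate systems. Then $\partial_\xi\partial_\eta=\partial_t^2-\partial_x^2$ and $\mathrm dx\dd t=2\dd\xi\dd\eta$. Setting
\[
a=\partial_\xi u=u_t+u_x,\qquad b=\partial_\eta u=u_t-u_x,
\]
we have $b(t,x)=-a(t,-x)$ and
\begin{equation}\label{eq:chain}
\partial_\xi z=\gamma+n\cdot a,\qquad\partial_\eta z=-\gamma+n\cdot b.
\end{equation}
The \emph{ray} $\xi$ is the segment $\{\xi\}\times[-\xi,T-\xi]$. It runs from $t=0$ to $t=T$.

A finite measure $\mu\ge0$ with compact support in $[0,T]\times(0,L)$ is called \emph{admissible} if its extension has the form
\[
\int\zeta\dd\mu=2\int_\R\int\zeta(\xi,\eta)\dd\mu_\xi(\eta)\dd\xi,
\]
where the $\mu_\xi$ are measures on the rays whose total mass $\Lambda(\xi)$ belongs to $L^2_{\rm loc}(\R)$. Such a measure does not charge any line $\xi=\mathrm{const}$. Being even, it does not charge any line $\eta=\mathrm{const}$ either.

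\section{Weak formulation and main theorems}\label{sec:weak}

\subsection{Impact law}

The solution of $u_{tt}-u_{xx}=F+n\mu$ with the data \eqref{eq:ibc} is given by d'Alembert's formula
\begin{equation}\label{eq:dal}
u(t,x)=\frac{u_0(x+t)+u_0(x-t)}2+\frac12\int_{x-t}^{x+t}u_1+\frac12\iint_{\Delta(t,x)}F+\frac12\int_{\Delta(t,x)}n\dd\mu,
\end{equation}
where $\Delta(t,x)=\{(t',x'):0\le t'\le t-|x-x'|\}$. For admissible $\mu$ and a.e.\ $\xi$ we define, at every point of the ray $\xi$,
\begin{equation}\label{eq:apm}
\begin{split}
a^+(\xi,\eta)&=a_0(\xi)+\int_{-\xi}^\eta F(\xi,\eta')\dd\eta'+\int_{[-\xi,\eta]}n\dd\mu_\xi,\qquad a_0(\xi)=(u_1+u_0')(2\xi),\\
a^-(\xi,\eta)&=a^+(\xi,\eta)-n(\xi,\eta)\,\mu_\xi(\{\eta\}).
\end{split}
\end{equation}
These are the values of $a$ just after and just before the point. We put $b^\pm(t,x)=-a^\pm(t,-x)$ and
\[
\bar a=\tfrac12(a^++a^-),\qquad\bar b=\tfrac12(b^++b^-).
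\]
All these functions are defined $\mu$-a.e.

\begin{lemma}[Work of the contact force]\label{lem:linear}
Let $\mu$ be admissible, $F\in L^2(Q;\R^N)$ and $n\in C(\overline Q;\R^N)$, and let $u$ be given by \eqref{eq:dal}.
\begin{enumerate}
\item For every $\eta$, the function $u(\cdot,\eta)$ is absolutely continuous with derivative $a^+(\cdot,\eta)=a^-(\cdot,\eta)$ a.e. The map $t\mapsto(u(t),u_t(t))\in H_0^1\times L^2$ has a bounded right-continuous representative on $[0,T)$. Its value at $t=0$ is $(u_0,u_1)$ if $\mu(\{t=0\})=0$.
\item In the sense of distributions in $Q$,
\begin{equation}\label{eq:work1}
\partial_t\tfrac12\big(|u_t|^2+|u_x|^2\big)-\partial_x(u_t\cdot u_x)=F\cdot u_t+\tfrac12\,n\cdot(\bar a+\bar b)\,\mu,
\end{equation}
and for every $t\in[0,T)$,
\begin{equation}\label{eq:work2}
\E(t)=\E_0+\int_0^t\!\!\int_0^LF\cdot u_t+\frac12\int_{[0,t]\times(0,L)}n\cdot(\bar a+\bar b)\dd\mu.
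\end{equation}
\item For every $x_0\in(0,L)$, the function $u(\cdot,x_0)$ is locally absolutely continuous in $(0,T)$, with derivative $\frac12(\bar a+\bar b)(\cdot,x_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Along a.e.\ ray, $a^+$ is right-continuous and of bounded variation. Moreover, $|a^\pm|$ is bounded by $|a_0|+\int|F|\dd\eta+C\Lambda$, which is an $L^2_{\rm loc}$ function of $\xi$ alone.

(i) Write the last two integrals in \eqref{eq:dal} as iterated integrals and differentiate in $\xi$. This gives $a^+$. The line $\eta=\mathrm{const}$ is $\mu$-null, so $a^+=a^-$ a.e.\ on it. Dominated convergence and the continuity of translations show that $t\mapsto a^+(t,\cdot)$ is right-continuous in $L^2(-L,L)$. The remaining claims follow from $u_t=\frac12(a^++b^+)$ and $u_x=\frac12(a^+-b^+)$.

(ii) The product rule for functions of bounded variation gives, on a.e.\ ray,
\[
|a^+(\xi,\eta)|^2=|a_0(\xi)|^2+2\int_{-\xi}^\eta a\cdot F\dd\eta'+2\int_{[-\xi,\eta]}\bar a\cdot n\dd\mu_\xi .
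\]
All terms are locally integrable in $\xi$. Hence $\partial_\eta|a|^2=2a\cdot F+2\bar a\cdot n\,\mu$, and by symmetry $\partial_\xi|b|^2=2b\cdot F+2\bar b\cdot n\,\mu$. The left-hand side of \eqref{eq:work1} equals $\frac14(\partial_\eta|a|^2+\partial_\xi|b|^2)$, which proves \eqref{eq:work1}. Since $\E(t)=\frac14\int_{-L}^L|a^+(t,x)|^2\dd x$, integration of the displayed identity over one period gives \eqref{eq:work2}.

(iii) For a.e.\ $x$ we have $\partial_tu(\cdot,x)=\frac12(a^++b^+)(\cdot,x)$. Again by dominated convergence and the continuity of translations, the right-hand side converges in $L^1_{\rm loc}(0,T)$ to $\frac12(a^-+b^+)(\cdot,x_0)$ as $x\searrow x_0$, and to $\frac12(a^++b^-)(\cdot,x_0)$ as $x\nearrow x_0$. As $u$ is continuous, both limits equal $\partial_tu(\cdot,x_0)$. So does their mean.
\end{proof}

In view of \eqref{eq:chain}, the condition that both characteristic derivatives of the gap are reversed at an impact reads
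\begin{equation}\label{eq:law}
\gamma+n\cdot\bar a=0,\qquad-\gamma+n\cdot\bar b=0\qquad\mu\text{-a.e. on }\{t<T,\ x\notin Z\}.
\end{equation}
The next statement plays the role of the energetic characterization in \cite[Proposition 4.1]{HK11}.

\begin{proposition}[Energetic characterization]\label{prop:char}
Assume (A1)--(A4). Let $u$ and an admissible $\mu$ satisfy \eqref{eq:dal}, with $F$ and $n$ as in \eqref{eq:notation}. Suppose that $z\ge0$ and that $\mu$ is concentrated on $\{z=0\}$. Then \eqref{eq:law} is equivalent to the following two conditions together:
\begin{gather}
\gamma+n\cd\bar a\ge0,\qquad-\gamma+n\cdot\bar b\ge0\qquad\mu\text{-a.e. on }\{t<T,\ x\notin Z\},\label{eq:onesided}\\
\E(t)\le\E_0+\int_0^t\!\!\int_0^LF\cdot u_t\qquad\text{for a.e. }t\in(0,T).\label{eq:EI}
\end{gather}
In this case \eqref{eq:local} holds, \eqref{eq:EI} is an equality for every $t\in[0,T)$, and $\mu(\{t=0\})=0$.
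\end{proposition}

\begin{proof}
Fix $x_0\in(0,L)$. The derivative of $z(\cdot,x_0)$ vanishes a.e.\ on its zero set. By Lemma \ref{lem:linear} (iii), this derivative is $\frac12n\cdot(\bar a+\bar b)$. The restriction of the admissible measure $\mu$ to $\{x=x_0\}$ is absolutely continuous with respect to $\mathrm dt$. As $Z$ is countable, we conclude that
\[
n\cdot(\bar a+\bar b)=0\qquad\mu\text{-a.e. on }\{x\in Z\}.
\]
Outside $Z$, the function $n\cdot(\bar a+\bar b)$ is the sum of the two expressions in \eqref{eq:law}. Hence, by Lemma \ref{lem:linear} (ii), the law \eqref{eq:law} implies \eqref{eq:local} and equality in \eqref{eq:EI}. Conversely, under \eqref{eq:onesided} both summands are non-negative. By \eqref{eq:work2} and \eqref{eq:EI}, the integral of their sum is non-positive. Thus both vanish.

It remains to consider $t=0$. The restriction of $\mu$ to this line is absolutely continuous with respect to $\mathrm dx$, with density $\lambda=\mu_\xi(\{-\xi\})$. Almost everywhere on $\{z(0,\cdot)=0\}$ we have $\gamma+n\cdot u_0'=0$. So a.e.\ on $\{\lambda>0\}$ the law \eqref{eq:law} gives
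\[
0=\gamma+n\cdot\bar a=n\cdot u_1+\tfrac12\lambda|n|^2 .
\]
The right-hand side is positive by (A2) and (A4). Therefore $\lambda=0$ a.e.
\end{proof}

The following notion is that of \cite{Sch80a}, written for a general constraint and supplemented by the balance of total energy.

\begin{definition}[Conservative solution]\label{def:sol}
A function $u\in L^\infty(0,T;H^1_0)\cap W^{1,\infty}(0,T;L^2)$ is a conservative solution of \eqref{eq:model}--\eqref{eq:ibc} if:
\begin{enumerate}
\item $(u,u_t)$ is right-continuous from $[0,T)$ to $H_0^1\times L^2$ and equals $(u_0,u_1)$ at $t=0$;
\item $g(x,u)\ge0$, and \eqref{eq:mom} holds in the sense of distributions with a finite measure $\mu\ge0$ on $Q$ concentrated on $\{g(x,u)=0\}$;
\item \eqref{eq:local} holds in the sense of distributions in $Q$;
\item $\E(t)=\E_0+\int_0^t\int_0^Lf(s,x,u)\cdot u_t\dd x\dd s$ for every $t\in[0,T)$.
\end{enumerate}
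\end{definition}

\subsection{Regularization}

For $\eps\in(0,1]$ we consider, with the conditions \eqref{eq:ibc}, the equation
\begin{equation}\label{eq:pen}
\partial_t^2u_\eps-\partial_x^2u_\eps=f(t,x,u_\eps)+\mu_\eps\nabla_yg(x,u_\eps),\qquad\mu_\eps=e^{-g(x,u_\eps)/\eps}.
\end{equation}
The quantities associated with $u_\eps$ are denoted by $z_\eps,n_\eps,\gamma_\eps,F_\eps,a_\eps$ and $\E_\eps$.

\begin{theorem}[Existence for the regularized problem]\label{thm:pen}
Assume (A1)--(A4). Then \eqref{eq:pen}, \eqref{eq:ibc} has a solution $u_\eps\in C([0,T];H_0^1)\cap C^1([0,T];L^2)$. Every such solution satisfies
\begin{equation}\label{eq:penenergy}
\E_\eps(t)+\eps\int_0^L\mu_\eps(t,x)\dd x\le\E_0+\eps L+\int_0^t\!\!\int_0^LF_\eps\cdot\partial_tu_\eps\qquad\text{for all }t\in[0,T].
\end{equation}
\end{theorem}

\subsection{Limit problem}

\begin{theorem}[Existence of conservative solutions]\label{thm:exist}
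Assume (A1)--(A4). Then \eqref{eq:model}--\eqref{eq:ibc} has a conservative solution. More precisely, every sequence of regularized solutions with $\eps\searrow0$ has a subsequence which converges, uniformly on $\overline Q$ and strongly in $H^1(Q;\R^N)$, to a conservative solution. The pressure of this solution is admissible, and the impact law \eqref{eq:law} holds.
\end{theorem}

\begin{theorem}[Non-uniqueness]\label{thm:nonunique}
Let $N=1$, $f=0$ and $g=y-\varphi(x)$, where $\varphi\in C^2([0,L])$ and $\varphi(0),\varphi(L)<0$. Suppose that $\varphi''(x_0)<0$ for some $x_0$. Then there are data $u_0\in W^{1,\infty}$, $u_1\in L^\infty$ satisfying (A4) which admit two conservative solutions. Both satisfy \eqref{eq:law}, and they do not coincide on any initial time interval.
\end{theorem}

Schatzman \cite{Sch80a} proved that, for $f=0$, $\varphi''\ge0$ and ends off the obstacle, each datum satisfying (A4) has exactly one solution with local conservation of energy. We use her theorem only for the ``if'' part of the following consequence.

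\begin{corollary}\label{cor:iff}
Let $N=1$, $f=0$ and $g=y-\varphi(x)$ with $\varphi\in C^2([0,L])$ and $\varphi(0),\varphi(L)<0$. A conservative solution exists for all data satisfying (A4). It is unique for all such data if and only if $\varphi''\ge0$.
\end{corollary}

\begin{remark}
\begin{enumerate}
\item Theorem \ref{thm:exist} covers radially symmetric membranes on annuli in $\R^d$, for every $d$. If $U$ is the displacement, put $u=r^{(d-1)/2}U$. This produces the force $f=-\frac14(d-1)(d-3)r^{-2}u$.
\item For a bouncing particle, uniqueness can fail for smooth forces or boundaries \cite{Sch78}, but it holds when they are analytic \cite{Bal00}. Theorem \ref{thm:nonunique} shows that for a string it fails even for a parabolic obstacle. Passing to $z=u-\varphi$, it also fails for a string under constant gravity above a flat floor.
\item The proof of Theorem \ref{thm:exist} uses the exponential form of the penalty. We make no claim about other penalizations.
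\end{enumerate}
\end{remark}

\section{Proof of the existence theorems}\label{sec:proof}

\subsection{Regularized case}

Bounded subsets of $L^\infty(0,T;H_0^1)\cap W^{1,\infty}(0,T;L^2)$ are bounded in $C^{0,1/2}(\overline Q)$, since $\|v\|_\infty^2\le2\|v\|_{L^2}\|v'\|_{L^2}$ on $H^1_0(0,L)$. They are therefore relatively compact in $C(\overline Q)$.

\begin{proof}[Proof of Theorem \ref{thm:pen}]
We use the Galerkin method with the sine basis. The finite-dimensional systems have local solutions by Carath\'eodory's theorem. The penalty force is the negative gradient of the positive potential $\eps e^{-g/\eps}$. Testing with the velocity, and using (A3) and Gronwall's lemma, we obtain an energy bound independent of the dimension. The Galerkin solutions thus exist on $[0,T]$, and a subsequence converges uniformly. The nonlinear terms then converge in $L^2(Q)$, so the limit solves \eqref{eq:pen}.

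A solution of the linear wave equation with right-hand side in $L^2(Q)$ has the stated regularity and satisfies the energy identity. Inequality \eqref{eq:penenergy} follows from $\mu_\eps n_\eps\cdot\partial_tu_\eps=-\eps\,\partial_t\mu_\eps$ and $\mu_\eps(0,\cdot)\le1$.
\end{proof}

\subsection{Vanishing regularization: $\eps\searrow0$}

Subsequences are not relabeled, and $C$ denotes constants independent of $\eps$.

\begin{lemma}[Uniform convergence]\label{lem:unif}
For a subsequence, $u_\eps\to u$ uniformly and weakly-$\star$ in $L^\infty(0,T;H_0^1)\cap W^{1,\infty}(0,T;L^2)$. Moreover:
\begin{enumerate}
\item $z_\eps\to z$, $n_\eps\to n$ and $\gamma_\eps\to\gamma$ uniformly;
\item $F_\eps\to F$ in $L^2(Q)$, and $|F_\eps|\le h$ for some $h\in L^2(Q)$;
\item $z\ge0$, and the energy inequality \eqref{eq:EI} holds.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:penenergy}, (A3) and Gronwall's lemma, $\E_\eps(t)+\eps\int_0^L\mu_\eps(t,x)\dd x\le C$ for all $t\in[0,T]$. This gives the convergence of $u_\eps$. Then (i) and (ii) follow from (A1) and (A3).

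If $z$ were negative somewhere, we would have $z_\eps\le-c<0$ on a fixed open set for small $\eps$. This contradicts $\eps\iint_Q\mu_\eps\le C$. Finally, multiply \eqref{eq:penenergy} by a bounded non-negative function of $t$ and integrate. Weak lower semicontinuity gives \eqref{eq:EI}.
\end{proof}

We extend $h$ evenly and periodically. On a.e.\ ray, d'Alembert's formula gives
\begin{equation}\label{eq:aeps}
a_\eps(\xi,\eta)=a_0(\xi)+\int_{-\xi}^\eta(F_\eps+\mu_\eps n_\eps)(\xi,\eta')\dd\eta'.
\end{equation}
Consequently,
\begin{equation}\label{eq:alpha}
|a_\eps(\xi,\eta)|\le C\alpha_\eps(\xi),\qquad\alpha_\eps(\xi):=1+|a_0(\xi)|+\int_{-\xi}^{T-\xi}(h+\mu_\eps)\dd\eta .
\end{equation}

\begin{lemma}[Estimates along rays]\label{lem:rays}
For a further subsequence:
\begin{enumerate}
\item $\alpha_\eps\rightharpoonup\alpha$ in $L^2_{\rm loc}(\R)$ for some $\alpha$;
\item $\mu_\eps\dd x\dd t$ converges weakly-$\star$ on $\overline Q$ to an admissible measure $\mu$ concentrated on $\{z=0\}$, and \eqref{eq:dal} holds;
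\item $a_\eps(\cdot,\eta)\rightharpoonup a^\pm(\cdot,\eta)$ in $L^2(-\eta,T-\eta)$ for every $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By (A2), the contact set $\mathcal C=\{z=0\}\cap\overline Q$ is a compact subset of $[0,T]\times(0,L)$ on which $n\ne0$. Choose a smooth field $\psi$, vanishing near $x=0,L$, with $\psi\cdot n\ge2$ on $\mathcal C$, and extend it oddly and periodically. For small $\eps$ we have $\psi\cdot n_\eps\ge1$ on a fixed neighborhood of $\mathcal C$. Outside any neighborhood of $\mathcal C$, we have $\mu_\eps\to0$ uniformly. Hence $\mu_\eps\le\mu_\eps\,\psi\cdot n_\eps+C$ everywhere.

We integrate this inequality over a ray, insert $\mu_\eps n_\eps=\partial_\eta a_\eps-F_\eps$ and integrate by parts:
\[
\int_{-\xi}^{T-\xi}\mu_\eps\dd\eta\le C\Big(1+|a_0(\xi)|+|a_\eps(\xi,T-\xi)|+\int_{-\xi}^{T-\xi}(|a_\eps|+h)\dd\eta\Big).
\]
By the energy bound, the right-hand side is bounded in $L^2_{\rm loc}(\R)$.

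(ii) By (i), the measures have bounded mass and their $\xi$-marginals are bounded in $L^2_{\rm loc}$. A limit measure $\mu$ therefore has its marginal in $L^2_{\rm loc}$, and it is supported in $\mathcal C$. By the disintegration theorem it is admissible. The boundary of $\Delta(t,x)$ relative to the strip $[0,T]\times\R$ consists of characteristic segments and is $\mu$-null. Since $n_\eps\to n$ uniformly, we can pass to the limit in d'Alembert's formula.

(iii) The functions $a_\eps(\cdot,\eta)=\partial_\xi u_\eps(\cdot,\eta)$ are bounded in $L^2$ by \eqref{eq:alpha}. Their weak limit is identified by the uniform convergence of $u_\eps$ and Lemma \ref{lem:linear} (i).
\end{proof}

We come to the central step.

\begin{lemma}[One-sided impact inequality]\label{lem:key}
For a.e.\ $\xi$, the inequality $\gamma+n\cdot\bar a\ge0$ holds at every point of the ray $\xi$ at which $z=0$, $t<T$ and $x\notin Z$.
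\end{lemma}

\begin{proof}
Let $R=[\xi_1,\xi_2]\times[\eta_1,\eta_2]$ be a non-degenerate rectangle with rational vertices such that $\xi_1+\eta_2>0$ and $\xi_2+\eta_2<T$. Put $R^+=R\cap\{t\ge0\}$. The section of $R^+$ over $\xi\in[\xi_1,\xi_2]$ is the interval $[\eta_*(\xi),\eta_2]$, where $\eta_*(\xi)=\max\{\eta_1,-\xi\}$. It has positive length.

Let $(\gamma_R,n_R)$ be the value of $(\gamma,n)$ at some point of $R^+$, and set
\[
\omega_R=\operatorname{diam}R+\operatorname{osc}_{R^+}\gamma+\operatorname{osc}_{R^+}n,\qquad H_R(\xi)=\int_{\eta_*}^{\eta_2}h(\xi,\eta)\dd\eta .
\]
For small $\eps$ we have $|\gamma_\eps-\gamma_R|+|n_\eps-n_R|\le\omega_R$ on $R^+$. The constants $C$ below do not depend on $R$.

\medskip\noindent\textit{(i) A regularized minimum.} Define
\[
I_\eps(\xi)=\int_{\eta_*}^{\eta_2}\mu_\eps\dd\eta,\qquad S_\eps=-\eps\log I_\eps,\qquad\langle v\rangle_\eps=\frac1{I_\eps}\int_{\eta_*}^{\eta_2}v\,\mu_\eps\dd\eta .
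\]
Since $z_\eps\to z$ uniformly and $z$ is continuous, we have for every $\xi\in[\xi_1,\xi_2]$
\begin{equation}\label{eq:laplace}
S_\eps(\xi)\to S(\xi):=\min_{\eta_*(\xi)\le\eta\le\eta_2}z(\xi,\eta)\ge0 .
\end{equation}
The function $\mu_\eps$ is positive and belongs to $H^1\cap C^0$ on $R^+$, with $\partial_\xi\mu_\eps=-\eps^{-1}\mu_\eps\partial_\xi z_\eps$. Thus $I_\eps$ is positive and absolutely continuous, and
\[
I_\eps'=-\frac1\eps\int_{\eta_*}^{\eta_2}\mu_\eps\,\partial_\xi z_\eps\dd\eta-\eta_*'\,\mu_\eps(\xi,\eta_*).
\]
Because $\eta_*'\le0$, formula \eqref{eq:chain} yields
\begin{equation}\label{eq:Sprime}
S_\eps'\le\langle\gamma_\eps+n_\eps\cdot a_\eps\rangle_\eps\le\gamma_R+n_R\cdot\langle a_\eps\rangle_\eps+C\omega_R\alpha_\eps .
\end{equation}

\noindent\textit{(ii) The weighted mean of $a_\eps$.} The weight in this mean is the pressure itself, which also governs the change of $a_\eps$ along the ray. Fix $\xi$ and put
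\[
\rho(\eta)=\int_{\eta_*}^\eta\mu_\eps(\xi,\eta')\dd\eta',\qquad r_\eps=\omega_R\alpha_\eps(\xi)+H_R(\xi).
\]
By \eqref{eq:aeps},
\begin{equation}\label{eq:affine}
|a_\eps(\xi,\eta)-a_\eps(\xi,\eta_*)-\rho(\eta)\,n_R|\le r_\eps\qquad\text{for all }\eta\in[\eta_*,\eta_2].
\end{equation}
Moreover, $\rho(\eta_2)=I_\eps$ and
\[
\langle\rho\rangle_\eps=\frac1{I_\eps}\int_{\eta_*}^{\eta_2}\rho\,\rho'\dd\eta=\frac12\rho(\eta_2).
\]
We take the mean of \eqref{eq:affine} and compare it with \eqref{eq:affine} at $\eta=\eta_2$. This gives
\[
\Big|\langle a_\eps\rangle_\eps-\frac{a_\eps(\xi,\eta_*)+a_\eps(\xi,\eta_2)}2\Big|\le\frac32r_\eps .
\]
Together with \eqref{eq:Sprime}, we obtain for a.e.\ $\xi$
\begin{equation}\label{eq:linearbound}
S_\eps'(\xi)\le\gamma_R+n_R\cdot\frac{a_\eps(\xi,\eta_*)+a_\eps(\xi,\eta_2)}2+C\big(\omega_R\alpha_\eps(\xi)+H_R(\xi)\big).
\end{equation}

\noindent\textit{(iii) Passage to the limit.} Where $\eta_*=-\xi$, we have $a_\eps(\xi,\eta_*)=a_0(\xi)=a^-(\xi,\eta_*)$. Elsewhere $\eta_*=\eta_1$. By Lemma \ref{lem:rays}, the right-hand side of \eqref{eq:linearbound} therefore converges weakly in $L^2(\xi_1,\xi_2)$ to
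\[
\Phi_R(\xi)=\gamma_R+n_R\cdot\frac{a^-(\xi,\eta_*)+a^+(\xi,\eta_2)}2+C\big(\omega_R\alpha(\xi)+H_R(\xi)\big).
\]
Using \eqref{eq:laplace}, we find
\[
S(\xi')-S(\xi)\le\int_\xi^{\xi'}\Phi_R\qquad\text{for all }\xi_1\le\xi<\xi'\le\xi_2 .
\]
If $S(\xi)=0$, the left-hand side is non-negative. Hence
\begin{equation}\label{eq:Phi}
\Phi_R(\xi)\ge0\quad\text{at every Lebesgue point }\xi\in(\xi_1,\xi_2)\text{ of }\Phi_R\text{ with }S(\xi)=0 .
\end{equation}

\noindent\textit{(iv) Localization.} There are only countably many rectangles. Outside a single null set of values $\xi$, we may thus assume that $\xi$ is a Lebesgue point of $\Phi_R$ whenever $\xi_1<\xi<\xi_2$. We may also assume that $\alpha(\xi)<\infty$, that $h(\xi,\cdot)$ is integrable, and that \eqref{eq:apm} is defined.

Let $(\xi,\eta)$ be a point of such a ray with $z=0$, $t<T$ and $x\notin Z$. Choose rectangles as above which contain this point in their interior and shrink to it. This is possible also if $t=0$, by taking $\xi-\xi_1<\eta_2-\eta$. For each of them $S(\xi)=0$, so \eqref{eq:Phi} applies.

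The functions $\gamma$ and $n$ are continuous at $(\xi,\eta)$, because $x\notin Z$ and there is no contact at the ends. Therefore $\omega_R\to0$ and $(\gamma_R,n_R)\to(\gamma,n)(\xi,\eta)$. Furthermore, $H_R(\xi)\to0$, $a^-(\xi,\eta_*)\to a^-(\xi,\eta)$ and $a^+(\xi,\eta_2)\to a^+(\xi,\eta)$. The claim follows from \eqref{eq:Phi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
By Lemmas \ref{lem:unif} and \ref{lem:rays}, the pair $(u,\mu)$ satisfies the hypotheses of Proposition \ref{prop:char} and the energy inequality \eqref{eq:EI}. A null set of rays is $\mu$-null. So Lemma \ref{lem:key} gives the first inequality in \eqref{eq:onesided} on the whole periodic strip. The second one is the first one at the mirror point $(t,-x)$.

Proposition \ref{prop:char} now yields \eqref{eq:law}, \eqref{eq:local}, the energy balance and $\mu(\{t=0\})=0$. Together with Lemma \ref{lem:linear} (i), this shows that $u$ is a conservative solution. Finally, \eqref{eq:penenergy} and the energy balance give
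\[
\limsup_{\eps\searrow0}\int_0^T\E_\eps(t)\dd t\le\int_0^T\E(t)\dd t .
\]
Hence the weak convergence in $H^1(Q;\R^N)$ is strong.
\end{proof}

\section{Proof of the non-uniqueness theorem}\label{sec:non}

By \eqref{eq:dal}, an impact raises the string by a constant in the region whose backward cones contain the whole impact. We first exhibit an impact whose strength \emph{increases} when the incoming string is raised. It thus amplifies a difference in height between two solutions. An infinite chain of such impacts, accumulating at $t=0$, then creates a difference from identical data.

\subsection{An amplifying impact}

Let $q(s)=s/2-s^2$. For $P\in C^1([-1,1])$ and $d>0$, define on the square $[0,1]^2$
\[
w(\xi,\eta)=d+P(\xi-\eta)+q(\xi)+q(\eta).
\]

\begin{lemma}[Amplification]\label{lem:cell}
There are $\delta\in(0,\frac18)$ and $\theta>0$ such that the following holds whenever $\|P-\frac12s^2\|_{C^1([-1,1])}\le\theta$ and $d\in\{\delta,2\delta\}$.
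\begin{enumerate}
\item The set $\Sigma=\{w=0\}$ is the graph of a strictly decreasing $C^1$ function, and $w_\xi,w_\eta<0$ on $\Sigma$.
\item Let $\nu$ be the measure $2|w_\xi|\,|\mathrm d\xi|=2|w_\eta|\,|\mathrm d\eta|$ on $\Sigma$. Then
\[
v(\xi,\eta)=w(\xi,\eta)+\nu([0,\xi]\times[0,\eta])
\]
is non-negative on the square and vanishes on $\Sigma$. The one-sided values of $v_\xi$ on the two sides of $\Sigma$ are opposite, and so are those of $v_\eta$.
\item The total mass $J(P,d)$ of $\nu$ depends continuously on $P\in C^1$, is at most $2$, and satisfies
\[
\delta\le J(P,2\delta)-J(P,\delta)\le3\delta .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $P=\frac12s^2$ we have $w=d+\frac12t(1-t)$, where $t=\xi+\eta$. Put $c=(\frac14+2d)^{1/2}$, so that $\frac12<c<1$ for $0<d<\frac14$. Then $\Sigma$ is the segment $t=\frac12+c$. On it $w_\xi=w_\eta=-c$, and its projection onto the $\xi$-axis has length $\frac32-c$. The mass of $\nu$ is therefore
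\[
J_0(d)=2c\big(\tfrac32-c\big)=3\big(\tfrac14+2d\big)^{1/2}-\tfrac12-4d\le\tfrac98 .
\]
Since $J_0'(0)=2$, we can fix $\delta\in(0,\frac18)$ with $\delta<J_0(2\delta)-J_0(\delta)<3\delta$.

For general $P$, the function $w$ differs from the previous one by $O(\theta)$ in $C^1$. For small $\theta$ it is positive on $\{t\le1\}$, negative at $(1,1)$, and has negative partial derivatives on $\{t\ge1\}$. The implicit function theorem gives (i), with $\Sigma$ joining the sides $\eta=1$ and $\xi=1$. It also gives the continuity of $J$ and $J(P,d)=J_0(d)+O(\theta)$. This proves (iii).

The two expressions for $\nu$ agree because $w_\xi\dd\xi+w_\eta\dd\eta=0$ along $\Sigma$. Below and on $\Sigma$ we have $v=w\ge0$. Across $\Sigma$, the derivatives $v_\xi$ and $v_\eta$ jump by $2|w_\xi|$ and $2|w_\eta|$, respectively, so they are reversed. A point above $\Sigma$ has the form $(\xi'+s,\eta)$ with $(\xi',\eta)\in\Sigma$ and $0<s\le\frac32-c+O(\theta)$. At this point
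\[
w=-cs-\tfrac12s^2+O(\theta s),\qquad v=w+2cs+O(\theta s)=s\big(c-\tfrac12s+O(\theta)\big).
\]
As $\frac32-c<2c$, we have $v>0$ if $\theta$ is small.
\end{proof}

\subsection{A chain of impacts}

\begin{proof}[Proof of Theorem \ref{thm:nonunique}]
By continuity we may assume $x_0\in(0,L)$. Put $\kappa=-\varphi''(x_0)>0$ and center the characteristic coordinates at $(0,x_0)$, so that $x-x_0=\xi-\eta$. Let
\[
P(s)=\kappa^{-1}\big(\varphi(x_0)+\varphi'(x_0)s-\varphi(x_0+s)\big).
\]
Fix $0<r<\min\{x_0,L-x_0\}$ such that $P(s)\ge s^2/3$ and $|P'(s)|\le\frac12$ for $|s|\le r$. Outside $[-r,r]$ we redefine $P$ so that it is $\frac12$-Lipschitz on $\R$. The functions $P_\ell(s)=\ell^{-2}P(\ell s)$ converge to $\frac12s^2$ in $C^1([-1,1])$ as $\ell\searrow0$.

Let $\ell_1\le\min\{\frac12,r/84\}$ be so small that Lemma \ref{lem:cell} applies to $P_\ell$ for all $\ell\le\ell_1$. One more smallness condition on $\ell_1$ is imposed in step (iv).

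\medskip\noindent\textit{(i) The scales.} The function
\[
D(\ell)=\ell^2\big(\delta+J(P_\ell,2\delta)-J(P_\ell,\delta)\big)
\]
is continuous and satisfies $2\delta\ell^2\le D(\ell)\le4\delta\ell^2$. By the intermediate value theorem we can choose recursively
\[
\ell_{k+1}\in\big[\ell_k/2,\ \ell_k/\sqrt2\big]\quad\text{with}\quad D(\ell_{k+1})=\delta\ell_k^2 .
\]
For $i=1,2$ set $M_k^i=\sum_{j>k}\ell_j^2J(P_{\ell_j},i\delta)$. Then
\begin{equation}\label{eq:M}
0\le M_k^i\le2\ell_k^2,\qquad M_k^2-M_k^1=\sum_{j>k}\delta(\ell_{j-1}^2-\ell_j^2)=\delta\ell_k^2 .
\end{equation}

\noindent\textit{(ii) Two gap functions.} Let $I_k=[20\ell_k,21\ell_k]$ and $\mathcal I=\{0\}\cup\bigcup_kI_k$. The points of $\mathcal I$ to the left of $I_k$ have distance at least $5\ell_k$ from $I_k$. Define $A(0)=0$ and
\[
A(s)=\tfrac12\big(\delta\ell_k^2-M_k^1\big)+\ell_k^2\,q(s/\ell_k-20)\qquad\text{for }s\in I_k .
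\]
On $I_k$ we have $|A|\le\frac32\ell_k^2$ and $|A'|\le\frac32\ell_k$. So $A$ is $1$-Lipschitz on the compact set $\mathcal I$. We extend it to $\R$ by
\begin{equation}\label{eq:ext}
A(s)=\min_{s'\in\mathcal I}\big(A(s')+|s-s'|\big).
\end{equation}

Take the measure of Lemma \ref{lem:cell} for $(P_{\ell_k},i\delta)$, transport it to $I_k\times I_k$ by $(\xi,\eta)\mapsto\ell_k(20+\xi,20+\eta)$, and multiply it by $\ell_k^2$. Let $\nu^i$ be the sum of these measures over $k$. Both of its marginals have bounded densities. Put
\[
V^i(\xi,\eta)=\nu^i\big((-\infty,\xi]\times(-\infty,\eta]\big),\qquad W=P(\xi-\eta)+A(\xi)+A(\eta),\qquad v^i=W+V^i .
\]
The function $W$ does not depend on $i$, and $V^i=0$ where $\min\{\xi,\eta\}\le0$.

On $I_k\times I_k$, the squares with index $j>k$ contribute the constant $M_k^i$ to $V^i$, and those with $j<k$ contribute nothing. By \eqref{eq:M}, the constant terms in $v^i$ add up to
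\[
\delta\ell_k^2-M_k^1+M_k^i=i\delta\ell_k^2 .
\]
Hence, on $I_k\times I_k$, the function $\ell_k^{-2}v^i$ is the rescaled function $v$ of Lemma \ref{lem:cell} for $(P_{\ell_k},i\delta)$. In particular, $v^i\ge0$ on these squares, $v^i=0$ on the support of $\nu^i$, and both characteristic derivatives of $v^i$ are reversed $\nu^i$-a.e.

\medskip\noindent\textit{(iii) Positivity.} Suppose that one of $\xi,\eta$ lies in $I_k$ and the other lies in $\mathcal I$ to the left of $I_k$. Then $5\ell_k\le|\xi-\eta|\le r$, so
\[
v^i(\xi,\eta)\ge\tfrac{25}3\ell_k^2-3\ell_k^2>0 .
\]
Together with (ii) and $v^i(0,0)=0$, this shows $v^i\ge0$ on $\mathcal I\times\mathcal I$.

For $s\notin\mathcal I$, the minimum in \eqref{eq:ext} is attained at an endpoint $s'$ of the component of $\R\setminus\mathcal I$ containing $s$. For $s\in\mathcal I$ put $s'=s$. The marginals of $\nu^i$ have no mass between $s$ and $s'$, so $V^i(\xi,\eta)=V^i(\xi',\eta')$. Since $P$ is $\frac12$-Lipschitz, we get on $\R^2$
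\begin{equation}\label{eq:pos}
\begin{split}
v^i(\xi,\eta)&\ge v^i(\xi',\eta')+\tfrac12\big(|\xi-\xi'|+|\eta-\eta'|\big)\\
&\ge\tfrac12\big(\operatorname{dist}(\xi,\mathcal I)+\operatorname{dist}(\eta,\mathcal I)\big).
\end{split}
\end{equation}

\noindent\textit{(iv) The data.} For $|x-x_0|<r$ the function $\varphi+\kappa W$ solves the homogeneous wave equation, because $\varphi(x)+\kappa P(x-x_0)$ is affine there. Let $(u_0,u_1)$ be its Cauchy data on $|x-x_0|\le r$. On the two remaining intervals put $u_1=0$, and continue $u_0-\varphi$ affinely to the positive values $-\varphi(0)$ and $-\varphi(L)$.

At $t=0$ we have $W=v^i$, and $\min\{\xi,\eta\}=-|x-x_0|/2$. So \eqref{eq:pos} gives
\[
u_0(x)-\varphi(x)\ge\tfrac\kappa4|x-x_0|\qquad\text{for }|x-x_0|\le r .
\]
Thus $u_0$ touches the obstacle only at $x_0$, and (A4) holds.

Let $U$ be the solution of the homogeneous wave equation with the conditions \eqref{eq:ibc}. Its Lipschitz constant is bounded independently of $\ell_1$. Also, $u_0-\varphi$ has a positive lower bound on $|x-x_0|\ge r/2$ which is independent of $\ell_1$. Hence there is $0<t_*<\min\{T,r/2\}$, independent of $\ell_1$, such that for $t\le t_*$
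\[
U>\varphi\quad\text{if }|x-x_0|\ge r/2,\qquad U=\varphi+\kappa W\quad\text{if }|x-x_0|\le r/2 .
\]
We now require $42\ell_1<t_*$, so that $\mathcal I\times\mathcal I\subset\{t<t_*\}$.

\medskip\noindent\textit{(v) Conclusion.} For $t\le t_*$ put $u^i=U+\kappa V^i$ and $\mu^i=2\kappa\nu^i$. The measure $\mu^i$ is admissible. Formula \eqref{eq:dal} holds, since the mirror images of $\mu^i$ do not influence $[0,L]$ before time $t_*$. For $|x-x_0|\le r/2$ we have $u^i-\varphi=\kappa v^i$, and elsewhere $u^i=U>\varphi$. By (ii) and (iii), $u^i\ge\varphi$, the measure $\mu^i$ is concentrated on $\{u^i=\varphi\}$, and \eqref{eq:law} holds. Proposition \ref{prop:char} and Lemma \ref{lem:linear} show that $u^1$ and $u^2$ are conservative solutions on $[0,t_*)$ with the same data.

By \eqref{eq:pos} there is no contact at time $t_*$. Theorem \ref{thm:exist}, applied with initial time $t_*$, continues each solution up to $T$. Near $t_*$ both pieces solve the homogeneous wave equation with the same Cauchy data, so the concatenation is a conservative solution satisfying \eqref{eq:law}. Finally, \eqref{eq:M} gives
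\[
(u^2-u^1)(40\ell_k,x_0)=\kappa\delta\ell_k^2>0\qquad\text{for every }k .\qedhere
\]
\end{proof}

\end{document}
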